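\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage[centering,heightrounded]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\C{{\mathbb C}}
\def\R{{\mathbb R}}
\def\d{{\partial}}
\def\eps{\varepsilon}
\def\B{{\mathcal B}}
\def\E{{\mathcal E}}
\def\cL{{\mathcal L}}
\def\cP{{\mathcal P}}
\def\cD{{\mathcal D}}
\def\cZ{{\mathcal Z}}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}

\begin{document}

\title[Logarithmic Schr\"odinger equations with bounded data]
{Schr\"odinger equations of logarithmic type with bounded data:
the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Schr\"odinger equations with a logarithmic or saturable
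nonlinearity, for data with no decay, periodicity or limit at infinity.
In dimension $d\le7$ we prove global well-posedness in a space that
contains every function with four bounded derivatives. For $d\le 3$ the
solutions are bounded and spatial almost periodicity is preserved. For the
logarithm, well-posedness fails in every dimension $d\ge8$, even for
smooth data.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

This paper is devoted to the initial value problem
\begin{equation}\label{eq:nls}
 i\d_tu+\Delta u+f(|u|)u=0,\qquad u_{\mid t=0}=\varphi,
\end{equation}
on $\R^d$, for data that do not decay. The function
$f\in C^2((0,\infty))$ is real, and we assume that
\begin{equation}\label{eq:f}
 r|f'(r)|+r^2|f''(r)|\le\Lambda\qquad\text{for all }r>0.
\end{equation}
The main examples, with $\lambda\in\R$ of either sign, are:
\begin{itemize}
\item The logarithmic nonlinearity $f(r)=\lambda\ln(r^2)$ of \cite{BiMy},
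\item The saturable nonlinearities of optics, such as
$f(r)=\lambda r^2/(1+r^2)$.
\end{itemize}
The logarithmic equation is globally well-posed for data of finite mass;
see \cite{CH,CG,HO,CHO}. Finite energy data with modulus one at infinity
are treated in \cite{CF}.

For a general bounded datum the mass and the energy are infinite. Since
the speed of propagation is infinite too, they cannot simply be
localized. Dodson, Soffer and Spencer \cite{DSS}, who considered the cubic
equation, recorded global existence for smooth bounded data as an open
problem. The closest results on this problem are the following.
\begin{itemize}
\setlength{\itemsep}{3pt}
\item For polynomial nonlinearities and almost periodic data with summable
Fourier coefficients, local solutions exist \cite{Oh1}; see \cite{DLX,Xu}
for quasi-periodic data, the latter in higher dimension. A class of limit
periodic data on $\R$ gives global solutions \cite{Oh2}.
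\item On $\R$, data with four bounded derivatives give global solutions if
the cubic term is smoothed by a convolution \cite{DSS}.
\item The cubic equation on $\R$ is globally well-posed in modulation
spaces of bounded functions, by recent work of Kotani, Wang, Xu and Zhang
\cite{KWXZ} and of Klaus \cite{Kl}. Both proofs use complete
integrability.
\end{itemize}
We know of no published global well-posedness result that covers all
smooth bounded data for a local nonlinearity in dimension $d\ge2$. For the
logarithm we know of no local one either. Indeed, the free group loses
$d/2$ derivatives in the uniformly local Sobolev spaces $H^s_{\rm ul}$,
while smooth data may leave $H^s$ at once for $s>7/2$, as shown by
Chauleur and Ferriere \cite{ChF}.

We settle the problem for the logarithmic equation in all dimensions. A
wave of frequency $N$ travels a distance of order $N$ in unit time, so we
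measure it on balls of radius $N$. For $R\ge1$ and a time interval $J$, set
\[
 |\varphi|_R=\sup_{y\in\R^d}R^{-d/2}\|\varphi\|_{L^2(B(y,R))},\qquad
 \|u\|_{J,R}=\sup_{y\in\R^d}R^{-d/2}\|u\|_{L^2(J\times B(y,R))}.
\]
With the Littlewood--Paley operators recalled below, define $\B^s$ and
$X^s(J)$ by the norms
\[
 \|\varphi\|_{\B^s}=\sup_NN^s|P_N\varphi|_N,\qquad
 \|u\|_{X^s(J)}=\|u\|_{J,1}+\sup_NN^s\|P_{>N}u\|_{J,N}.
\]
Then $W^{4,\infty}\subset H^s_{\rm ul}\subset\B^s$ for $s\le4$. We write
$u\in X^s_{\rm loc}$ if $u\in X^s(J)$ for all bounded $J$. Solutions are
understood in the sense of distributions.

\begin{theorem}\label{thm:1}
Let $1\le d\le7$ and $3<s<7/2$, and assume \eqref{eq:f}. For every
$\varphi\in\B^s$, in particular for every $\varphi\in W^{4,\infty}(\R^d)$,
the problem \eqref{eq:nls} has a unique solution $u\in X^s_{\rm loc}$.
Moreover:
\begin{enumerate}
\item[(i)] $\|u(t)\|_{\B^s}\le Ce^{C|t|}\|\varphi\|_{\B^s}$ for all
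$t\in\R$, with $C=C(d,s,\Lambda)$.
\item[(ii)] If $\varphi_n$ is bounded in $\B^s$ and
$\varphi_n\to\varphi$ in $\mathcal D'$, then the solutions satisfy
$u_n\to u$ in $L^2_{\rm loc}(\R^{1+d})$, and $u_n(t)\to u(t)$ in
$\mathcal D'$ for every $t$.
\item[(iii)] If $d\le6$, then $u\in C(\R,L^2_{\rm ul})$. If $d\le3$, then
$u\in C(\R,L^\infty)$; if in addition $\varphi$ is Bohr almost periodic,
then so is $u(t)$, with the same frequency module.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:2}
Let $d\ge8$, $f(r)=\lambda\ln(r^2)$ with $\lambda\ne0$, and $T>0$. For
large integers $R$ there are data $\varphi_R\in1+C_c^\infty(\R^d)$, equal
to $1$ on $B(0,R)$ and bounded in every $W^{k,\infty}$ uniformly in $R$,
whose solutions $u_R\in1+L^\infty_{\rm loc}(\R,H^1)$ satisfy
\[
 \|u_R-1\|_{L^2((0,T)\times B(0,1))}\ge c\,R^{(d-8)/2},
\]
with $c>0$ independent of $R$.
\end{theorem}

These solutions belong to $X^s_{\rm loc}$ because $s<d/2$, and the
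constant $1$ is a solution. Hence Theorem~\ref{thm:1} is false for the
logarithm when $d\ge8$. For $d\ge9$ there is not even a local $L^2$ bound
in terms of the $W^{k,\infty}$ norms of the datum. Power nonlinearities
do not satisfy \eqref{eq:f}, and we claim nothing about them.

The proofs have three main ingredients.
\\[2pt]
\noindent\emph{1.\,Resonant frequencies.}
Near the zeros of $u$, the function $u\ln|u|$ has only $3/2$ derivatives,
as for the absolute value \cite{BM}. However, only its part with time
frequency $N^2$ drives waves of frequency $N$. We bound this part by
$N^{-s}$, modulo a real potential. We use local polynomial approximation
as in \cite{Do}, and a stopping time argument in the spirit of
quantitative stratification \cite{CNV}.
\\[2pt]
\noindent\emph{2.\,Local smoothing.}
At frequency $N$, a mass $N^{d-2s}$ can reach a given unit ball, but it
stays there for a time $1/N$ only \cite{CS}. The sum over $N$ converges if
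$2s>d-1$. This is compatible with $s<7/2$ exactly when $d\le7$.
\\[2pt]
\noindent\emph{3.\,Radiation from almost vanishing data.}
A smooth datum of size $1/N$ along concentric spheres emits a mass
$N^{-7}$ per unit volume at frequency $N$, which focuses at the center.
We follow this radiation by means of the $L^2$ Lipschitz estimate of
\cite{CH}, applied also to translates of the solution as in \cite{CHO}.
\\[2pt]
\indent
Section~\ref{sec:2} contains elementary and linear estimates. The a priori
bound is proved in Section~\ref{sec:3}. Theorem~\ref{thm:1} is proved in
Section~\ref{sec:4}, and Theorem~\ref{thm:2} in Section~\ref{sec:5}.

\subsection*{Notation}
For $N=1,2,4,\dots$, the operator $P_{\le N}$ has symbol $\chi(|\xi|/N)$,
where $\chi$ is smooth, equal to $1$ on $[0,1]$ and to $0$ on
$[2,\infty)$. We set $P_{>N}=1-P_{\le N}$, $P_{<1}=0$,
$P_{<N}=P_{\le N/2}$ for $N\ge2$, and $P_N=P_{\le N}-P_{<N}$. We omit $J$
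from $\|u\|_{J,R}$ when no confusion can arise. By covering,
\begin{equation}\label{eq:cover}
 |\varphi|_{R'}\lesssim|\varphi|_R\le(R'/R)^{d/2}|\varphi|_{R'}
 \qquad(1\le R\le R'),
\end{equation}
and likewise for $\|\cdot\|_R$. These norms are invariant under space
translations. So convolution in $x$ with an $L^1$ kernel is bounded, and
Bernstein's inequalities for derivatives hold. We put
\[
 \omega_h(x)=h^{-d}(1+|x|/h)^{-d-1},\qquad
 \Theta(a,b)=\frac{|b|^2}{|a|+|b|},\qquad \Theta(0,0)=0.
\]
If $m\in C_c^\infty$, the kernel of $m(hD)$ is $O(\omega_h)$. The function
$\Theta$ is Lipschitz, decreasing in $|a|$ and increasing in $|b|$.
Finally, $A\sim B$ means $A\lesssim B\lesssim A$.

\section{Elementary and linear estimates}\label{sec:2}

Set $g(\zeta)=f(|\zeta|)\zeta$ and $g(0)=0$. Inequality \eqref{eq:CH} below
is that of Cazenave and Haraux \cite{CH}.

\begin{lemma}\label{lem:g}
Let $\zeta_1,\zeta_2\in\C$ and $m=\max(|\zeta_1|,|\zeta_2|)>0$. Then
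\begin{gather}
 |g(\zeta_1)-g(\zeta_2)-f(m)(\zeta_1-\zeta_2)|\le\Lambda|\zeta_1-\zeta_2|,
 \label{eq:g1}\\
 \bigl|\IM\bigl[(\overline{\zeta_1-\zeta_2})(g(\zeta_1)-g(\zeta_2))\bigr]\bigr|
 \le\Lambda|\zeta_1-\zeta_2|^2.\label{eq:CH}
\end{gather}
If $f(1)=0$, then for every $L\ge1$,
\begin{equation}\label{eq:g2}
 |g(\zeta_1)-g(\zeta_2)|\lesssim\Lambda\bigl(L|\zeta_1-\zeta_2|
 +e^{-L}(1+m^2)\bigr).
\end{equation}
For $\zeta_0\in\C$ and $b>0$ there is an $\R$-affine map $A:\C\to\C$ with
\begin{equation}\label{eq:g3}
 |g(\zeta)-A(\zeta)|\lesssim\Lambda\Theta(\zeta_0,b)
 \qquad\text{for }|\zeta-\zeta_0|\le b.
\end{equation}
\end{lemma}

\begin{proof}
We have $|f(r)-f(r')|\le\Lambda|\ln(r/r')|$. If $m=|\zeta_1|$, the left side
of \eqref{eq:g1} is therefore at most
$\Lambda|\zeta_2|\ln(m/|\zeta_2|)\le\Lambda(m-|\zeta_2|)$. This gives
\eqref{eq:g1} and \eqref{eq:CH}, and also \eqref{eq:g2} when
$|\ln m|\le2L$. When $|\ln m|>2L$, use
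$|g(\zeta_j)|\lesssim\Lambda m|\ln m|\lesssim\Lambda e^{-L}(1+m^2)$.
If $|\zeta_0|\ge2b$, then \eqref{eq:g3} follows from Taylor's formula, since
$|D^2g(\zeta)|\lesssim\Lambda/|\zeta|$. Otherwise take $A(\zeta)=f(b)\zeta$.
\end{proof}

\begin{lemma}\label{lem:theta}
For smooth $v:\R^d\to\C$ and $0<h\le1\le R$,
\[
 |\Theta(v,h\nabla v)|_R^2\lesssim
 h^3|\nabla v|_R\bigl(|\nabla v|_R+|\nabla^2v|_R\bigr).
\]
\end{lemma}

\begin{proof}
By the monotonicity of $\Theta$, it suffices to bound $\Theta(F,hF')$, where
$F$ is $\RE v$ or $\IM v$ and $F'=\d_jF$. The function
$F'^2\arctan(F/(hF'))$, taken to be $0$ where $F'=0$, is locally Lipschitz.
Its derivative in $x_j$ is
\[
 \frac{hF'^4}{F^2+h^2F'^2}+O(|F'F''|).
\]
The first term is comparable to $h^{-3}\Theta(F,hF')^2$. Multiply by a
cutoff equal to $1$ on $B(y,R)$ and integrate by parts.
\end{proof}

The next lemma is a local smoothing estimate in which the size of the
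potential plays no role. Set
$\|G\|_N'=\sup_yN^{-d/2}\|G\|_{L^1(J,L^2(B(y,N)))}$, so that
$\|G\|'_N\le\|G\|_N$ if $|J|\le1$.

\begin{lemma}\label{lem:lin}
Let $J=[0,T]$ with $T\le1$. Let $W$ be real and bounded, with
$|\nabla W|\le N$. Let $v$ be a bounded solution of
$i\d_tv+\Delta v+Wv=G$ on $J$, with spatial frequencies in
$\{|\xi|\le2N\}$. Put $A=|v(0)|_N+\|G\|_N'$. Then
$\sup_J|v(t)|_N\lesssim A$. If the frequencies also lie in
$\{|\xi|\ge N/2\}$, then
\[
 \|v\|_R\lesssim(N/R)^{(d-1)/2}A\qquad(1\le R\le N).
\]
\end{lemma}

\begin{proof}
Let $\phi(x)=\chi(|x-y|/N)$. The mass identity and Bernstein's inequality
give
\[
 \tfrac{d}{dt}\|\phi v\|_{L^2}\lesssim N^{d/2}|v(t)|_N+\|\phi G\|_{L^2}.
\]
Integrate, take the supremum over $y$, and apply Gronwall's lemma. This
proves the first claim.

Next let $a=\phi^2\arctan((x_j-y_j)/R)$. The momentum identity reads
\begin{multline*}
 \frac{d}{dt}\IM\int a\bar v\,\d_jv
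 =2\RE\int(\nabla a\cdot\nabla\bar v)\d_jv
 +\int\bigl(a\,\d_jW-\tfrac12\d_j\Delta a\bigr)|v|^2\\
 +O\Bigl(\int|G|\bigl(|a\nabla v|+|v\nabla a|\bigr)\Bigr).
\end{multline*}
In the first integral on the right, the derivative of the arctangent
contributes at least $R^{-1}\int_{B(y,R)}|\d_jv|^2$. After integration in
time, all other terms are $O(N^{d+1}A^2)$ by the first claim. Hence
$\|\nabla v\|_R^2\lesssim N^{d+1}R^{1-d}A^2$. Finally,
$\|v\|_R\lesssim N^{-1}\|\nabla v\|_R$ by the frequency localization.
\end{proof}

\section{The a priori estimate}\label{sec:3}

In this section and the next, $d\le7$, $3<s<7/2$ and $I=[0,1]$. If
$u\in X^s(I)$ is a solution, then $g(u)$ is bounded in $L^{3/2}$ on unit
space-time cubes. By the equation, $P_{\le N}u$ is then bounded and H\"older
continuous. In particular $u(t)$ is defined for every $t$, and Duhamel's
formula holds in $\mathcal S'$.

\begin{proposition}\label{prop:ap}
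There is $\Lambda_0=\Lambda_0(d,s)\in(0,1]$ such that, if
$\Lambda\le\Lambda_0$, every solution $u\in X^s(I)$ of \eqref{eq:nls}
satisfies
\begin{equation}\label{eq:ap}
 \sup_{t\in I}|P_Nu(t)|_N+(R/N)^3\|P_Nu\|_R\lesssim N^{-s}\|\varphi\|_{\B^s}
 \qquad(1\le R\le N).
\end{equation}
In particular $\|u\|_{X^s(I)}\lesssim\|\varphi\|_{\B^s}$. The constants
depend only on $d$ and $s$.
\end{proposition}

For $\mu>0$, the function $\mu^{-1}e^{-if(\mu)t}u$ solves the equation with
$f$ replaced by $f(\mu\,\cdot)-f(\mu)$, which again satisfies \eqref{eq:f}.
Since \eqref{eq:ap} is homogeneous, we assume for the rest of the section
that
\[
 \|u\|_{X^s(I)}=1,\qquad f(1)=0,\qquad\Lambda\le1.
\]

\subsection{Approximation by polynomials}

We write $h=1/N$. On the strip $I\times\R^d$, with points $z=(t,x)$, we use
the metric $\varrho(z,z')=\max(|t-t'|^{1/2},|x-x'|)$. Let $Q_h(z)$ be the
ball of radius $h$ in the strip, and let
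$[F]_h(z)=(\fint_{Q_h(z)}|F|^2)^{1/2}$. By Fubini's theorem,
\begin{equation}\label{eq:avg}
 \|[F]_h\|_R\lesssim\|F\|_R,\qquad
 |[F]_h(t)|_R\lesssim\min\Bigl(h^{-1}\|F\|_R,\ \sup_{t'}|F(t')|_R\Bigr).
\end{equation}

Degrees of polynomials and orders of derivatives are parabolic, so that $t$
counts twice. Let $\cP_k$ be the space of complex polynomials of degree at
most $k$. Elements of $\cP_1$ are affine functions of $x$. If $p\in\cP_3$,
then $\d_tp$ and $\d_j^2p$ lie in $\cP_1$. Define
\[
 \alpha_h(z)=\min_{\ell\in\cP_1}\fint_{Q_h(z)}|g(u)-\ell|,\quad
 \beta_h(z)=\min_{p\in\cP_3}[u-p]_h(z),\quad
 \gamma_h(z)=\min_{\ell\in\cP_1}[u-\ell]_h(z).
\]
Let $\pi_h^z$ be the minimizer for $\beta_h(z)$. We will often use that all
norms on $\cP_3$ are equivalent.

Since $[u]_h^2\lesssim h^{-d-2}$, inequality \eqref{eq:g2} with
$L=(d+4)\ln(2/h)$ gives
\begin{equation}\label{eq:loglip}
 \fint_{Q_h}|g(u)-g(\ell)|\lesssim\Lambda\bigl(\ln(2/h)[u-\ell]_h+h^2\bigr)
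 \qquad\text{if }[\ell]_h\le[u]_h.
\end{equation}

Fix $0\le\psi\in C_c^\infty(B(0,1/2))$ with integral $1$, so that
$\hat\psi(\xi)\ne0$ for $|\xi|\le2$. For $N\ge2$, the operator $P_N$ is the
composition of some $m(hD)$, $m\in C_c^\infty$, with convolution by
$h^{-d}(\Delta\psi)(\cdot/h)$. This convolution annihilates $\cP_1$.
Duhamel's formula thus gives, pointwise in $x$,
\begin{equation}\label{eq:duh}
 P_Nu(t')=e^{i(t'-t)\Delta}P_Nu(t)+O\bigl(h^2\omega_h*\alpha_h(t)\bigr)
 \qquad(|t-t'|\le h^2,\ N\ge2).
\end{equation}

\begin{lemma}\label{lem:abc}
For $t\in I$ and $1\le R\le N=1/h$,
\[
 |\alpha_h(t)|_R\lesssim\Lambda h^{s-2}(N/R)^3,\qquad
 \|\beta_h\|_N\lesssim h^s,\qquad
 \|\gamma_h\|_N\lesssim h^2\ln(2/h).
\]
\end{lemma}

\begin{proof}
Let $v=P_{<N}u$, so that $\|u-v\|_N\lesssim h^s$. We first show that
\begin{equation}\label{eq:poinc}
\begin{aligned}
 \beta_h&\lesssim[u-v]_h+h^4[\nabla^4v]_h+h^2\alpha_h,\\
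 \gamma_h&\lesssim[u-v]_h+h^2[\nabla^2v]_h+h^2\fint_{Q_h}|g(u)|.
\end{aligned}
\end{equation}
Fix $z=(t,x)$. Let $\Pi$ be the orthogonal projection onto spatial
polynomials of degree at most $3$, for the weight $\psi((\cdot-x)/h)$, and
let $p=\Pi u$. By Poincar\'e's inequality at each time, $[u-p]_h$ is bounded
by the first two terms in the first line. Moreover,
\[
 \d_tp=i\Delta p+i\ell+i\Pi\Delta(u-p)+i\Pi(g(u)-\ell),
\]
where $\ell$ is a minimizer for $\alpha_h(z)$. The last two terms are
$O([u-p]_h+h^2\alpha_h)$ in $L^1_tL^\infty_x(Q_h)$; for the first of them,
integrate by parts. The polynomial solutions of $\d_tq=i\Delta q+i\ell$ of
spatial degree at most $3$ belong to $\cP_3$. Comparing $p$ with such a $q$
proves the first line. The second line is proved in the same way, with
affine functions and $\ell=0$.

Set $E_N=1+\sum_{K<N}K^2\sup_t|P_Ku(t)|_K$. By \eqref{eq:cover},
\[
 |v(t)|_N\lesssim E_N,\qquad
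 |\nabla v(t)|_R\lesssim(N/R)^{5/2}E_N,\qquad
 |\nabla^2v(t)|_R\lesssim(N/R)^{7/2}E_N.
\]
By \eqref{eq:avg}, $|[u-v]_h(t)|_N\lesssim h^{s-1}\le h^2$. Hence
\eqref{eq:poinc}, and \eqref{eq:loglip} with $\ell=0$, give
\begin{equation}\label{eq:gam}
 |\gamma_h(t)|_N\lesssim h^2\ln(2/h)E_N.
\end{equation}

Now let $\ell$ be the minimizer for $\gamma_h(z)$. By \eqref{eq:loglip} and
\eqref{eq:g3},
\[
 \alpha_h\lesssim\Lambda\bigl(\ln(2/h)\gamma_h+h^2
 +[\Theta(\ell,h\nabla\ell)]_h\bigr).
\]
The function $\Theta$ is Lipschitz, and
$h[\nabla(v-\ell)]_h\lesssim[v-\ell]_h+h^2[\nabla^2v]_h$. So we may replace
$\ell$ by $v$ in the last term, with an error
$O(\gamma_h+[u-v]_h+h^2[\nabla^2v]_h)$. Lemma~\ref{lem:theta},
\eqref{eq:gam} and \eqref{eq:cover} then give
\begin{equation}\label{eq:alp}
\begin{aligned}
 |\alpha_h(t)|_R&\lesssim\Lambda E_N\bigl(h^{3/2}(N/R)^3
 +h^2\ln^2(2/h)(N/R)^{7/2}\bigr)\\
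 &\lesssim\Lambda E_Nh^{s-2}(N/R)^3.
\end{aligned}
\end{equation}

Apply $e^{i(t-t')\Delta}$ to \eqref{eq:duh} and average over $t'$. This
yields $|P_Nu(t)|_N\lesssim N^{1-s}+N^{-s}E_N$, and therefore
\[
 E_{2N}\le(1+CN^{2-s})E_N+CN^{3-s}\qquad(N\ge2).
\]
The equation gives $E_2\lesssim1$. Since $s>3$, we get $E_N\lesssim1$. The
lemma follows from \eqref{eq:alp}, \eqref{eq:gam} and \eqref{eq:poinc},
because $\|\nabla^4v\|_N\lesssim N^{4-s}$.
\end{proof}

\subsection{The solution near its zeros}

Let $h\le1/16$ and $\eps=(7-2s)/5$. For $p\in\cP_3$ put
\[
 b=h^2\bigl(|\d_tp(z)|+h|\nabla\d_tp|\bigr),\qquad
 F(p;z)=\frac{b^{4-\eps}}
 {(|p(z)|+b)\,(|p(z)|+h|\nabla p(z)|+b)^{1-\eps}},
\]
with $F=0$ if $b=0$. This quantity will control the square of the resonant
part of $g(p)$.

\begin{lemma}\label{lem:main}
Let $\Lambda$ be small enough, and let $z\mapsto p_h^z\in\cP_3$ be
measurable, with $[u-p_h^z]_h(z)\lesssim\beta_{2h}(z)$. Then, for every
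$y\in\R^d$,
\[
 \int_{I\times B(y,N)}F(p_h^z;z)\,dz\lesssim N^dh^{2s}.
\]
\end{lemma}

\begin{proof}
All scales in this proof are dyadic. For $r>h$ set $p_r^z=\pi_r^z$. Let
$h\le r\le1/8$ and $\varrho(z,z')\le r$, and let $q$ be $p_r^z-p_r^{z'}$ or
$p_r^z-p_{2r}^z$. Comparison with $\pi_{4r}^z$ shows that
\begin{equation}\label{eq:chain}
 |\d^kq|\lesssim r^{-k}\beta_{4r}(z)\quad\text{on }Q_r(z),
\end{equation}
for every derivative $\d^k$ of order $k\le3$.

Let $\cD_r$ be the dyadic tiling of the strip by boxes of size
$r^2\times(r/4)^d$. These boxes have diameter at most $r$. Call a function
$Y$ \emph{$r$-admissible} if
\[
 \sum_D|D|\sup_DY^2\lesssim N^dr^{2s},
\]
where the sum is over the $D\in\cD_r$ that meet $I\times B(y,N)$. We have
$\sup_D\beta_{4r}\lesssim\inf_D\beta_{8r}$ and
$\sup_D\gamma_r\lesssim\inf_D\gamma_{2r}$. By Lemma~\ref{lem:abc} and
\eqref{eq:cover}, the functions $\beta_{4r}$, $r^2\ln(2/r)\gamma_r$ and $r^s$
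are therefore $r$-admissible.

We fix a small $\eta=\eta(d,s)>0$ and assume $\Lambda\le\eta$. The constants
in the admissibility bounds and in $\lesssim_\eta$ may depend on $\eta$. The
other constants do not.

\smallskip\noindent\emph{Step 1: points where the time derivative is small.}
Let $e_r(z)=|\nabla\d_tp_r^z|$. Put $m_r(z)=r^3e_r(z)$ if
$|\d_tp_r^z(z)|\le re_r(z)/\eta$, and $m_r(z)=0$ otherwise. We claim that
$m_r$ is $r$-admissible.

In each $D\in\cD_r$ with $\sup_Dm_r>0$, select a point $z$ with
$m_r(z)\ge\frac12\sup_Dm_r$. After splitting these points into $d$ groups,
we may assume that $|\d_j\d_tp_r^z|\ge e_r(z)/d$ for a fixed $j$. Let
$\rho(z)$ be the least $\rho\in[r,1/8)$ such that
\[
 \beta_{4\rho}(z)\ge\eta(r/\rho)^\eps\rho^3e_r(z).
\]
If there is none, set $\rho(z)=1/8$; in that case \eqref{eq:chain} gives
$e_r(z)\lesssim e_{1/8}(z)\lesssim1$. In both cases
\begin{equation}\label{eq:stop1}
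 m_r(z)\lesssim_\eta(r/\rho)^{3-\eps}\bigl(\beta_{4\rho}(z)+\rho^s\bigr),
 \qquad\rho=\rho(z).
\end{equation}

Take selected points $z,z'$ with $\rho(z)=\rho(z')=\rho>r$. Suppose that
they lie in the same box of $\cD_{\rho/2}$, and in the same row of $\cD_r$
parallel to the $x_j$ axis. Say $e=e_r(z)\ge e_r(z')$. Let $l\le\rho/2$ be
the least scale with $l\ge\max(r,\varrho(z,z'))$. We sum \eqref{eq:chain}
along the chain $p_r^z,\dots,p_l^z,p_l^{z'},\dots,p_r^{z'}$. Since time
derivatives are affine, this gives
$|\d_tp_r^z(z')-\d_tp_r^{z'}(z')|\lesssim\eta el$. Hence
\[
 e|x_j-x_j'|\lesssim er/\eta+\eta e(r+|x_j-x_j'|),
\]
and so $|x_j-x_j'|\lesssim r/\eta$. Thus, within a box of $\cD_\rho$, the
proportion of boxes of $\cD_r$ whose selected point has $\rho(z)=\rho$ is
$\lesssim_\eta r/\rho$. By \eqref{eq:stop1},
\[
 \sum_D|D|\sup_Dm_r^2\lesssim_\eta\sum_{\rho\ge r}(r/\rho)^{7-2\eps}N^d\rho^{2s}
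 \lesssim N^dr^{2s}.
\]

\smallskip\noindent\emph{Step 2: a second stopping time.}
Put
\[
 Y_r=\beta_{4r}+r^2\ln(2/r)\gamma_r+r^s+m_r,\qquad
 c(z)=|\d_tp_h^z(z)|+he_h(z).
\]
Then $Y_r$ is $r$-admissible. Let $r(z)$ be the least $r\in[h,1/8)$ with
\[
 Y_r(z)\ge\eta(h/r)^\eps r^2c(z),
\]
and let $r(z)=1/8$ if there is none. For $h\le\rho<r(z)$, \eqref{eq:chain}
gives $\d_tp_\rho^z(z)=\d_tp_h^z(z)+O(\eta c(z))$. Considering the two cases
in the definition of $m_\rho$, we then get
$\rho e_\rho(z)\lesssim\eta c(z)$. Using this bound at $\rho=h$, we find
$|\d_tp_\rho^z(z)|=(1+O(\eta))c(z)$ for all these $\rho$. In particular
$c(z)\lesssim1$ if $r(z)=1/8$. So in all cases
\begin{equation}\label{eq:stop2}
 c(z)\lesssim_\eta(r/h)^\eps r^{-2}Y_r(z),\qquad r=r(z).
\end{equation}

Where $r(z)=h$, we have $F\le h^4c^2\lesssim_\eta Y_h^2$, which suffices. Let
now $r>h$, $\rho=r/2$, $D\in\cD_\rho$ and $\cZ=\{z\in D:r(z)=r\}$. If $\cZ$
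is not empty, choose $z_0\in\cZ$ with $c_0=c(z_0)\ge\frac12\sup_{\cZ}c$. We
will prove that
\begin{equation}\label{eq:local}
 \int_{\cZ}F(p_h^z;z)\,dz\lesssim c_0^2h^7(r/h)^{2\eps}r^{d-1}.
\end{equation}
By \eqref{eq:stop2}, the right side is
$\lesssim_\eta(h/r)^{7-4\eps}|D|\sup_DY_r^2$. Since $7-4\eps>2s$, summation
over $D$ and $r$ then proves the lemma.

Let $p_*=p_\rho^{z_0}$. The bounds above and \eqref{eq:chain} show that
\begin{equation}\label{eq:pstar}
 |\d_tp_*(z_0)|=(1+O(\eta))c_0,\qquad
 \rho|\nabla\d_tp_*|\lesssim\eta c_0,\qquad c\sim c_0\ \text{on }\cZ.
\end{equation}
For $z\in\cZ$ write
\[
 p_0(z)=p_h^z(z),\quad p_1(z)=\nabla p_h^z(z),\quad
 q_0=p_0-p_*,\quad q_1=p_1-\nabla p_*.
\]
By \eqref{eq:chain}, $|q_0|+\rho|q_1|\lesssim\eta c_0\rho^2$. Given
$z,z'\in\cZ$, let $l$ be the least scale with $l\ge\max(h,\varrho(z,z'))$.
Then
\begin{equation}\label{eq:two}
\begin{aligned}
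 |q_1(z')-q_1(z)|&\lesssim\eta c_0l,\\
 |q_0(z')-q_0(z)-q_1(z)\cdot(x'-x)|&\lesssim\eta c_0l^2.
\end{aligned}
\end{equation}
Indeed, sum \eqref{eq:chain} over the scales between $l$ and $\rho$. This
shows that the derivatives of order $k=2,3$ of $p_l^z-p_*$ are
$O(\eta c_0l^{2-k})$ on $Q_l(z)$. So this polynomial and its gradient satisfy
\eqref{eq:two}. By summing over the scales between $h$ and $l$, we see that
they differ from $q_0$ and $q_1$ by $O(\eta c_0l^2)$ and $O(\eta c_0l)$,
both at $z$ and at $z'$.

\smallskip\noindent\emph{Step 3: sublevel sets.}
For $h^2\le\nu\le A^2$ let
$\Sigma=\{z\in\cZ:|p_0|\le c_0\nu,\ |p_1|\le c_0A\}$. We claim that
\begin{equation}\label{eq:sub}
 |\Sigma|\lesssim\nu\min(A,r)\,r^{d-1}.
\end{equation}
If $z,z'\in\Sigma$ and $x=x'$, then \eqref{eq:pstar} and \eqref{eq:two} give
$|t-t'|\lesssim\nu+\eta(h^2+|t-t'|)$. Hence $|t-t'|\lesssim\nu$. This proves
\eqref{eq:sub} when $A\ge r$.

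Suppose that $A<r$ and that $\Sigma$ is not empty. We now use the equation.
At a point of $\Sigma$ we have $|p_*|+\rho|\nabla p_*|\lesssim c_0\rho^2$. On
$Q_\rho(z_0)$, the polynomial $p_*$ is within $O(\gamma_\rho(z_0))$ of an
affine function. Hence $[u]_\rho(z_0)\lesssim c_0\rho^2+\gamma_\rho(z_0)$.
By \eqref{eq:loglip} and $Y_\rho(z_0)\le\eta\rho^2c_0$, it follows that
$\fint_{Q_\rho(z_0)}|g(u)|\lesssim\Lambda c_0$. Testing \eqref{eq:nls} against
smooth functions supported in $Q_\rho(z_0)$, we obtain
\[
 |i\d_tp_*+\Delta p_*|\lesssim\rho^{-2}\beta_\rho(z_0)+\Lambda c_0
 \lesssim\eta c_0\quad\text{on }D.
\]
By \eqref{eq:pstar}, there is $\sigma\in\C$ with $|\sigma|=1$ and
$\RE(\sigma\Delta p_*)\ge c_0/2$ on $D$. So the spatial cube of $D$ is
covered by the $2d$ convex sets
\[
 \bigl\{x:\RE(\sigma\d_j^2p_*)\ge c_0/(2d),\ \pm\IM(\sigma\d_j^2p_*)\ge0\bigr\}.
\]

Fix one of these sets. Let $z,z'\in\Sigma$ be such that $x,x'$ lie in it and
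differ only in the coordinate $j$. By \eqref{eq:pstar} and \eqref{eq:two},
\[
 |\d_jp_*(t,x')-\d_jp_*(t,x)|\lesssim c_0(A+\eta l).
\]
The lower bound on $\RE(\sigma\d_j^2p_*)$ gives $|x-x'|\lesssim A+\eta l$.
The real and imaginary parts of $\sigma\d_jp_*(t,\cdot)$ are monotone on the
segment $[x,x']$, so
\[
 |p_*(t,x')-p_*(z)-\nabla p_*(z)\cdot(x'-x)|\lesssim c_0(A+\eta l)^2.
\]
Together with \eqref{eq:two}, this yields
\[
 p_0(z')-p_0(z)=(t'-t)\d_tp_*(z')+p_1(z)\cdot(x'-x)
 +O\bigl(c_0(A^2+\eta l^2)\bigr).
\]
Hence $|t-t'|\lesssim A^2+\eta l^2$. It follows that
$l^2\lesssim A^2+\eta l^2$, and so $|x-x'|\lesssim A$. Thus the part of
$\Sigma$ above our convex set meets each $(t,x_j)$-plane in a set of area
$O(A\nu)$. This proves \eqref{eq:sub}.

Finally, split $\cZ$ according to the dyadic numbers $\nu,A$ for which
\[
 \tfrac12c_0\nu<|p_0|+c_0h^2\le c_0\nu,\qquad
 \tfrac12c_0hA<|p_0|+h|p_1|+c_0h^2\le c_0hA.
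\]
Then $h^2\le\nu\le hA\le A^2$. On the corresponding piece,
$F\lesssim c_0^2h^{8-2\eps}\nu^{-1}(hA)^{\eps-1}$. By \eqref{eq:sub},
\[
 \int_{\cZ}F\lesssim c_0^2h^7r^{d-1}\sum_{A\ge h}(A/h)^\eps\ln(2A/h)\min(1,r/A),
\]
which gives \eqref{eq:local}.
\end{proof}

\subsection{The resonant part of the nonlinearity}

Fix $0\le\theta\in C_c^\infty((0,1/8))$ with integral $1$. For $t$ in
$I_h=[0,1-h^2/2]$, define the smoothed second difference in time
\[
 \mathcal K u(t,x)=\iint\theta''(\tau)\psi(y)\,u(t+h^2\tau,x-hy)\,d\tau\,dy.
\]
The operator $\mathcal K$ annihilates $\cP_3$. Hence
$|\mathcal Ku|\lesssim\min([u]_h,\beta_h)$.

\begin{lemma}\label{lem:res}
Let $\Lambda$ be small enough and $N\ge16$. There is a bounded real function
$W$ such that $|\nabla W|\lesssim\Lambda N$ and
\[
 \|\mathcal Kg(u)-W\mathcal Ku\|_{I_h,N}\lesssim\Lambda h^s.
\]
\end{lemma}

\begin{proof}
Let $a_0=[u]_h+h^s$. Comparison with $\pi_{2h}^{(t,x)}$ gives a constant
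$C_1\ge2$ such that $a_0(t,y)\le C_1(a_0+\beta_{2h})(t,x)$ for $|x-y|\le h$.
Define
\[
 a(t,x)=\sup_yC_1^{-|x-y|/h}a_0(t,y),\qquad W=f(a).
\]
Then $|\nabla\ln a|\lesssim N$, so $|\nabla W|\lesssim\Lambda N$. We iterate
the inequality for $a_0$ along the segment from $x$ to $y$, and use
$\beta_{2h}(t,x')\lesssim\fint_{B(x',h)}\beta_{4h}(t,\cdot)$. This gives
$a_0\le a\lesssim a_0+\omega_h*\beta_{4h}$. Therefore
\begin{equation}\label{eq:r1}
 |f(a)-f(a_0)|\,|\mathcal Ku|\lesssim\Lambda\frac a{a_0}\min(a_0,\beta_h)
 \lesssim\Lambda(\beta_h+\omega_h*\beta_{4h}).
\end{equation}

Fix $z$. Freeze $a_0=a_0(z)$, and put $p=\pi_h^z$ and
$g_0(\zeta)=g(\zeta)-f(a_0)\zeta$. We claim that
\begin{equation}\label{eq:r2}
 \fint_{Q_h(z)}|g_0(u)-g_0(p)|\lesssim\Lambda(\beta_h+h^s).
\end{equation}
If $[p]_h<a_0/2$, then $a_0\le2(\beta_h+h^s)$, and it suffices to use
$|g_0(\zeta)|\lesssim\Lambda(a_0+|\zeta|^2/a_0)$. Suppose that
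$[p]_h\ge a_0/2$. By \eqref{eq:g1},
\[
 |g_0(u)-g_0(p)|\lesssim\Lambda|u-p|
 \Bigl(1+\frac{|u|+|p|}{a_0}+\ln^+\frac{a_0}{|p|}\Bigr).
\]
The Remez inequality of \cite{BG} states that
$\sup_V|q|\le(4n|V|/|V'|)^k\sup_{V'}|q|$ for a real polynomial $q$ of
ordinary degree $k$, a convex body $V\subset\R^n$ and a measurable
$V'\subset V$. So $|p|\le\delta a_0$ only on a fraction $O(\delta^{1/3})$ of
$Q_h(z)$. The parenthesis thus has bounded mean square, and \eqref{eq:r2}
follows from the Cauchy--Schwarz inequality.

It remains to estimate $\mathcal Kg_0(p)=\mathcal Kg(p)$ at $z$. Since $p$ is
affine in $t$, \eqref{eq:g3} gives
\[
 |\mathcal Kg(p)(z)|\lesssim\Lambda\fint_{Q_h(z)}\Theta(p,b),\qquad
 b=h^2\bigl(|\d_tp(z)|+h|\nabla\d_tp|\bigr).
\]
If $z$ is replaced by another point of $Q_h(z)$, then $b$ changes by a
bounded factor. Hence, on $Q_h(z)$ and for $b>0$,
\[
 \frac{\Theta(p,b)^2}{F(p;\cdot)}\lesssim
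 1+\frac{b^\eps h|\nabla p|}{(|p|+b)^{1+\eps}}.
\]
The right side has bounded mean. Indeed, let $q$ be $\RE p$ or $\IM p$. On
each coordinate line, $q$ has at most three intervals of monotonicity, so
$\int b^\eps|\d_jq|(|q|+b)^{-1-\eps}dx_j\lesssim1$. By the Cauchy--Schwarz
inequality,
\begin{equation}\label{eq:r3}
 |\mathcal Kg(p)(z)|^2\lesssim\Lambda^2\fint_{Q_h(z)}F(\pi_h^z;z')\,dz'.
\end{equation}

Integrate \eqref{eq:r3} over $z\in I_h\times B(y,N)$, and write $z'=z+z_1$.
For fixed $z_1$, Lemma~\ref{lem:main} applies to
$p_h^{z'}=\pi_h^{z'-z_1}$, where we take $p_h^{z'}=\pi_h^{z'}$ if $z'-z_1$ is
outside the strip. So the integral is $O(\Lambda^2N^dh^{2s})$. The terms in
\eqref{eq:r1} and \eqref{eq:r2} are bounded by Lemma~\ref{lem:abc}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ap}]
Let $N\ge16$ and $v=P_N\mathcal Ku$. On $I_h$,
\[
 i\d_tv+\Delta v+Wv=G,\qquad
 G=[W,P_N]\mathcal Ku-P_N\bigl(\mathcal Kg(u)-W\mathcal Ku\bigr).
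\]
The commutator is $O(\Lambda\,\omega_h*\beta_h)$. Hence
$\|G\|_N\lesssim\Lambda h^s$.

Consider the symbol
\[
 m(\xi)=\hat\psi(\xi)\int\theta''(\tau)e^{-i\tau|\xi|^2}d\tau
 =-|\xi|^4\hat\psi(\xi)\int\theta(\tau)e^{-i\tau|\xi|^2}d\tau.
\]
It does not vanish for $1/2\le|\xi|\le2$. If $t\in I$, $t'\in I_h$ and
$|t-t'|\le h^2/2$, then \eqref{eq:duh} gives
\begin{equation}\label{eq:nf}
 v(t')=m(hD)e^{i(t'-t)\Delta}P_Nu(t)+O\bigl(h^2\omega_h*\alpha_h(t)\bigr).
\end{equation}
By Lemma~\ref{lem:abc}, $|v(0)|_N\lesssim h^s(\|\varphi\|_{\B^s}+\Lambda)$.
Apply Lemma~\ref{lem:lin} to $v$, noting that $(d-1)/2\le3$. Then invert the
multiplier in \eqref{eq:nf}, with $t'=t$ if $t\in I_h$ and $t'=t-h^2/2$
otherwise. Using Lemma~\ref{lem:abc} again, we obtain
\begin{equation}\label{eq:ap2}
 \sup_I|P_Nu(t)|_N+(R/N)^3\|P_Nu\|_R\lesssim
 N^{-s}\bigl(\|\varphi\|_{\B^s}+\Lambda\bigr).
\end{equation}
For $N\le8$ we have $\|P_Ng(u)\|_N'\lesssim\Lambda$, so \eqref{eq:ap2} follows
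from the first part of Lemma~\ref{lem:lin} with $W=0$.

Since $s>3$, summing \eqref{eq:ap2} over $N\ge R$ gives
$1=\|u\|_{X^s(I)}\lesssim\|\varphi\|_{\B^s}+\Lambda$. If $\Lambda_0$ is small,
this forces $\|\varphi\|_{\B^s}\gtrsim1$, and \eqref{eq:ap2} becomes
\eqref{eq:ap}.
\end{proof}

\section{The Cauchy problem in $\B^s$}\label{sec:4}

We now prove Theorem~\ref{thm:1}. The function $u(t/4^k,x/2^k)$ solves the
equation with $4^{-k}f$, and a fixed dilation changes our norms by bounded
factors. A constant in $f$ is removed by a phase factor. So we may assume
that $f(1)=0$ and that $\Lambda$ is small compared with $\Lambda_0$. Then
(i) follows by applying Proposition~\ref{prop:ap} on successive unit
intervals, in both time directions.

\subsection{Uniqueness}

We combine \eqref{eq:g2} with local smoothing. For data of finite mass, local
smoothing was used to prove uniqueness in \cite{Ha}.

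Let $u,\tilde u\in X^s_{\rm loc}$ be solutions with the same datum in $\B^s$.
It suffices to show that they agree on $[0,\tau]$ for some
$\tau=\tau(d,s)>0$. Let $A$ be a large constant, let $L$ be a large
parameter, and let $\Gamma\in[AL,4AL]$ be a power of $4$. Set
\[
 w(t,x)=(u-\tilde u)(t/\Gamma,x/\sqrt\Gamma),\qquad0\le t\le\Gamma.
\]
By \eqref{eq:g2}, $i\d_tw+\Delta w=G_1+G_2$, where
$|G_1|\lesssim A^{-1}|w|$ and $G_2$ is $O(\Gamma^Ce^{-L})$ in $L^1$ on unit
cubes. Here and below the exponent $C$ depends only on $d$ and $s$. Factors
that depend on $u,\tilde u$ are absorbed into $\Gamma^C$ by taking $L$
large. On $J=[k,k+1]\subset[0,\Gamma]$ we thus have
\[
 \|P_{\le N}(G_1+G_2)\|_N'\lesssim A^{-1}\|w\|_{J,N}+(N\Gamma)^Ce^{-L},
\]
and the same bound holds with $P_N$. Rescaling \eqref{eq:ap} gives
\begin{equation}\label{eq:tail}
 \|P_Nw\|_{J,R}\lesssim\Gamma^CN^{3-s}R^{-3}\qquad(N>R\ge1).
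\end{equation}

Fix $\sigma=(3+s)/2$ and a dyadic $N_0$, and put
\[
 Z(t)=\max_{N\le N_0}N^\sigma|P_{\le N}w(t)|_N,\qquad
 Y_k=\max_{N\le N_0}N^\sigma\|w\|_{J,N}.
\]
For dyadic $R\le N_0$, write $w=P_{\le R}w+\sum_{N>R}P_Nw$. We estimate
$P_{\le R}w$ by the first part of Lemma~\ref{lem:lin}, the terms with
$R<N\le N_0$ by its second part, and the remaining terms by
\eqref{eq:tail}. Since $\sigma>3$, this gives
\[
 Y_k+Z(k+1)\lesssim Z(k)+A^{-1}Y_k
 +\Gamma^C\bigl(N_0^Ce^{-L}+N_0^{\sigma-s}\bigr).
\]
Choose $A$ so that the term $A^{-1}Y_k$ is absorbed, and take
$N_0\sim e^{L/(2C)}$. Then
\[
 Y_k+Z(k+1)\le C_2\bigl(Z(k)+\Gamma^Ce^{-cL}\bigr),
\]
where $A$, $c>0$ and $C_2\ge2$ depend only on $d$ and $s$. As $Z(0)=0$, we get
$Y_k\lesssim C_2^{\tau\Gamma}\Gamma^Ce^{-cL}$ for $k+1\le\tau\Gamma$. With
$\tau=c/(8A\ln C_2)$, this is $O(\Gamma^Ce^{-cL/2})$. Undoing the scaling and
letting $L\to\infty$, we conclude that $u=\tilde u$ on $[0,\min(\tau,1)]$.

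\subsection{Existence and continuity}

\begin{lemma}\label{lem:comp}
Let $f_n$ satisfy \eqref{eq:f} with constant $\Lambda_0$, and let $f_n\to f$
locally uniformly on $(0,\infty)$. Let $u_n\in X^s_{\rm loc}$ solve the
corresponding equations, with data $\varphi_n$ that are bounded in $\B^s$ and
converge to $\varphi$ in $\mathcal D'$. Then $u_n$ converges, in the sense of
Theorem~\ref{thm:1}\,(ii), to a solution $u\in X^s_{\rm loc}$ of
\eqref{eq:nls}.
\end{lemma}

\begin{proof}
We work on a bounded time interval. By Proposition~\ref{prop:ap}, $u_n$ is
bounded in $X^s$, $u_n(t)$ is bounded in $\B^s$, and
$\|P_{>N}u_n\|_1\lesssim N^{3-s}$. The functions $f_n(|u_n|)u_n$ are bounded in
$L^{3/2}$ on unit cubes. So, for each $N$, the sequence $P_{\le N}u_n$ is
bounded and equicontinuous. A subsequence therefore converges in the stated
sense. The nonlinear terms converge in $L^1_{\rm loc}$, and the limit lies in
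$X^s_{\rm loc}$ by lower semicontinuity. By uniqueness, the whole sequence
converges.
\end{proof}

Suppose first that $d=7$. Choose bounded functions $f_n$ of the form
$f_n(r)=f(e^{\sigma_n(\ln r)})$, where $\sigma_n$ is smooth and bounded, equals
the identity on $[-n,n]$, and satisfies $|\sigma_n'|+|\sigma_n''|\lesssim1$.
They satisfy \eqref{eq:f} with constant $C\Lambda$. Let $\phi$ be a Schwartz
function with $\phi(0)=1$ and with frequencies in $\{|\xi|\le1/4\}$. For
dyadic $n$, put $\varphi_n=\phi(\cdot/n)P_{\le n}\varphi\in L^2$.
Multiplication by $\phi(\cdot/n)$ only couples comparable dyadic frequencies,
so $\varphi_n$ is bounded in $\B^s$.

The nonlinearity $f_n(|\zeta|)\zeta$ is globally Lipschitz. Hence there is a
solution $u_n\in C(\R,L^2)$ with datum $\varphi_n$. It lies in
$X^s_{\rm loc}$, because
\[
 \|P_{>N}u_n\|_{J,N}\lesssim N^{-7/2}\|u_n\|_{L^2(J\times\R^7)}.
\]
Lemma~\ref{lem:comp} now gives existence.

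If $d<7$, regard $\varphi$ as a function on $\R^7$ that does not depend on
the last $7-d$ variables. For such functions, our norms on $\R^d$ and on
$\R^7$ are equivalent. By uniqueness, the solution on $\R^7$ does not depend
on these variables either. This gives existence on $\R^d$.

Statement (ii) is Lemma~\ref{lem:comp} with $f_n=f$.

\subsection{Boundedness and almost periodicity}

By (i), \eqref{eq:cover} and Bernstein's inequality, on bounded time
intervals
\begin{equation}\label{eq:emb}
 |P_Nu(t)|_1\lesssim N^{d/2-s}\|\varphi\|_{\B^s},\qquad
 \|P_Nu(t)\|_{L^\infty}\lesssim N^{d-s}\|\varphi\|_{\B^s}.
\end{equation}
Each $P_Nu$ lies in $C(\R,L^\infty)$. This proves the two continuity
statements in (iii).

Let $d\le3$, let $\varphi$ be almost periodic, and suppose that
$\varphi(\cdot+y_n)-\varphi(\cdot+y_n')\to0$ uniformly. Every subsequence has
a further subsequence along which both translates converge locally to the
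same element of $\B^s$. By (ii), and the uniform H\"older bound contained in
\eqref{eq:emb}, we get $u(t,y_n)-u(t,y_n')\to0$. Hence the map
$\varphi(\cdot+y)\mapsto u(t,y)$ extends continuously to the hull of
$\varphi$. The hull is a compact abelian group whose dual is the frequency
module of $\varphi$. So $u(t)$ is almost periodic, and its module is
contained in that of $\varphi$. Reversing time gives equality.
Theorem~\ref{thm:1} is proved.

\section{Focusing in dimension $d\ge8$}\label{sec:5}

We prove Theorem~\ref{thm:2}. Let $g(\zeta)=\lambda\zeta\ln|\zeta|^2$. For
every $\delta>0$,
\begin{equation}\label{eq:g4}
 |g(1+\zeta)|\lesssim_\delta|\zeta|+|\zeta|^{1+\delta}.
\end{equation}
So $g$ maps $1+H^1$ to $L^2$. By \eqref{eq:CH}, if
$u,V\in1+L^\infty(I,H^1)$ and $u$ is a solution, then for $t\in I$
\begin{equation}\label{eq:stab}
 \|(u-V)(t)\|_{L^2}\lesssim\|(u-V)(0)\|_{L^2}
 +\int_0^t\|i\d_tV+\Delta V+g(V)\|_{L^2}.
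\end{equation}
Each $\varphi\in1+H^1$ therefore gives a unique solution in
$1+L^\infty_{\rm loc}(\R,H^1)$, and
$\|u(t)-1\|_{H^1}\lesssim\|\varphi-1\|_{H^1}$ on $I$. Indeed, replace $f$ by
$f_n$, compare the solution with $1$ and with its own translates by
\eqref{eq:stab}, and pass to the limit by local compactness; compare
\cite{CF,CHO}.

It suffices to treat small $T$. Unless indicated, the constants below are
independent of $T$ and $R$. We take $R$ large in terms of $T$, and
$o(\cdot)$ refers to $R\to\infty$ with $T$ fixed.

Fix $b\in C_c^\infty((0,1))$ with $-2\le b\le0$, such that $1+b$ has exactly
two zeros, both simple, and $b''>0$ at each of them. Set
\[
 N=R/T,\qquad M=\lfloor TR\rfloor,\qquad\E=M^{1/2}N^{-7/2},\qquad
 \vartheta=t+1/N.
\]
Here $N$ need not be dyadic. For $r\in\R$ define
\[
 p(r)=1+\sum_{k=0}^{M-1}b(r-R-k),\qquad\phi=p+\frac iN(1-p).
\]
The data are $\varphi_R(x)=\phi(|x|)$. They have the stated properties, and
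the solution $u=u_R$ is radial by uniqueness. Unmarked norms below are those
of $L^2(\R,dr)$.

\subsection{A model on the line}

Let $\mu(r)=\mu_0(r/R)$, where $\mu_0>0$ is smooth, is constant outside a
compact set, and equals $r^{d-1}$ on $[1/4,4]$. The operator
$\cL=\mu^{-1}\d_r\mu\,\d_r$ is self-adjoint in $L^2(\mu\,dr)$, whose norm is
equivalent to $\|\cdot\|$. It coincides with the radial Laplacian on
$[R/4,4R]$.

\begin{lemma}\label{lem:model}
On $[0,T]\times\R$ there is a smooth solution $v=1+w$ of
$i\d_tv+\cL v+g(v)=0$ with $v(0)=\phi$. It satisfies
\begin{gather}
 \|w\|_{H^2}+\|\d_tv\|\lesssim M^{1/2},\qquad
 |v-\phi|\lesssim\vartheta\lesssim|v|\le3,\label{eq:m1}\\
 \int_0^T\bigl(\|\d_t^2v\|+\|\d_t^2g(v)\|\bigr)dt\lesssim T\ln(1/T)N^4\E,
 \label{eq:m2}\\
 \sup_{[0,T]}\|w\|_{L^2(\Omega)}+\frac1R\int_0^T\|\d_rw\|_{L^2(\Omega)}dt
 \lesssim\E,\qquad\Omega=\R\setminus[R/2,3R].\label{eq:m3}
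\end{gather}
\end{lemma}

\begin{proof}
As in Section~\ref{sec:4}, modify $f$ outside $[N^{-2},3]$ so that it becomes
constant near $0$ and near $\infty$. We do so with \eqref{eq:f} and
$|f(r)|\lesssim|\ln r|$ holding uniformly in $N$, and with a modification on
$[3,\infty)$ that does not depend on $N$. The resulting nonlinearity
$\tilde g$ is smooth, and $|\tilde g(\zeta)|\lesssim|\zeta-1|$. Let $v$ and $U$
solve
\[
 i\d_tv+\cL v+\tilde g(v)=0,\qquad i\d_tU+\d_r^2U+\tilde g(U)=0,
\]
both with datum $\phi$. They are global and lie in $1+C(\R,H^k)$ for all $k$.
The estimate \eqref{eq:stab} holds for both equations. Comparing $v$ with $1$
and with its time translates, and using the equation, we get the first bound
in \eqref{eq:m1}. The same bound holds for $U$.

Since $\mu'/\mu=O(1/R)$, \eqref{eq:stab} also gives
$\|v-U\|\lesssim tM^{1/2}/R$. By interpolation with $H^2$,
\begin{equation}\label{eq:vU}
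 \|v-U\|_{L^\infty}\lesssim(t/R)^{3/4}M^{1/2}
 \le T^{1/4}t^{3/4}N^{-1/4}\le T^{1/4}\vartheta.
\end{equation}
Theorem~\ref{thm:1} applies to $U$, with $d=1$. By \eqref{eq:emb}, $U(t)$ is
bounded in $C^{s-1}$, where $s-1>2$. So $\d_tU$ is bounded. By interpolation
and the equation, $\d_tU$ is uniformly H\"older continuous in time. Thus, for
some $\delta>0$,
\[
 U=\phi+it\bigl(\phi''+\tilde g(\phi)\bigr)+O(t^{1+\delta}).
\]
Where $|p|$ is below a small fixed constant, we have $p''\ge c$ and
$|\tilde g(\phi)|\le c/2$, so that $\IM U\gtrsim\vartheta$. Elsewhere
$|U|\gtrsim1$. Together with \eqref{eq:vU}, this proves \eqref{eq:m1} for
small $T$. In particular $\tilde g(v)=g(v)$, and
\[
 |Dg(v)|\lesssim\ln(1/\vartheta),\qquad|D^2g(v)|\lesssim1/\vartheta.
\]

The equation gives $\cL^2v=-\d_t^2v+i\d_tg(v)-\cL g(v)$. Since
$\|\d_rv\|_{L^4}^2\lesssim\|w\|_{L^\infty}\|w\|_{H^2}$, it follows that
\begin{equation}\label{eq:H4}
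 \|w\|_{H^4}\lesssim\|\d_t^2v\|+M^{1/2}/\vartheta.
\end{equation}
Apply the Gagliardo--Nirenberg inequality
$\|F''\|_{L^4}^2\lesssim\|F\|_{L^\infty}\|F\|_{H^4}$ to $F=v-\phi$. By the
equation, \eqref{eq:m1} and \eqref{eq:H4}, we get
$\|\d_tv\|_{L^4}^2\lesssim M^{1/2}+\vartheta\|\d_t^2v\|$. Therefore
\[
 \|\d_t^2g(v)\|\lesssim\ln(1/\vartheta)\|\d_t^2v\|+M^{1/2}/\vartheta.
\]
At $t=0$ we have $|\phi|\gtrsim|p|+1/N$, and the zeros of $p$ are simple. So
\[
 \|\d_t^2v(0)\|\lesssim M^{1/2}\ln N+\bigl\||\phi'|^2/|\phi|\bigr\|
 \lesssim(MN)^{1/2}=N^4\E.
\]
Differentiate the equation twice in time and apply Gronwall's lemma. As
$M^{1/2}\ln N=o(N^4\E)$, we obtain $\|\d_t^2v\|\lesssim N^4\E$ on $[0,T]$.
This proves \eqref{eq:m2}. By \eqref{eq:H4}, it also gives
$\int_0^T\|w\|_{H^4}\,dt\lesssim TN^4\E$.

For \eqref{eq:m3}, let
$\rho(r)=\min\bigl(1,\,(1+8\operatorname{dist}(r,[R,2R]))/R\bigr)$ and
$A_k=N^{-k}\|\rho^{4-k}\d_r^kw\|$. Since $|\rho'|\lesssim1/R\le N\rho^2$,
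integration by parts gives $A_k^2\lesssim A_{k-1}(A_k+A_{k+1})$ for
$k=1,2,3$. Hence $A_1\lesssim A_0+A_4$. The mass identity for $w$ with weight
$\rho^8\mu$, together with $N/R=1/T$, gives
\[
 A_0(t)\lesssim A_0(0)+\frac1T\int_0^t(A_0+A_4).
\]
Here $A_0(0)\lesssim R^{-4}M^{1/2}=o(\E)$ and $T^{-1}\int_0^TA_4\lesssim\E$.
By Gronwall's lemma, $\sup A_0+T^{-1}\int_0^TA_1\lesssim\E$. Since $\rho=1$
on $\Omega$, this implies \eqref{eq:m3}.
\end{proof}

\subsection{Comparison with the solution on $\R^d$}

Let $\chi_R$ be a smooth cutoff at scale $R$, equal to $1$ on $[R/2,3R]$ and
supported in $[R/4,4R]$. With $r=|x|$, set
\[
 V=1+\chi_Rw,\qquad e=u-V,\qquad\kappa(r)=(r/R)^{(d-1)/2}.
\]
From now on, unmarked norms are taken on $r>0$. We have
\[
 i\d_tV+\Delta V+g(V)=[\cL,\chi_R]w+g(V)-\chi_Rg(v).
\]
Both $[\cL,\chi_R]w$ and $g(V)-\chi_Rg(v)$ are supported in
$\overline\Omega$. The first is $O(R^{-1}|\d_rw|+|w|)$ and the second is
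$O(|w|)$. So \eqref{eq:stab}, \eqref{eq:m3} and the $H^1$ bound for $u$ give
\begin{equation}\label{eq:e}
 \|\kappa e\|\lesssim\E,\qquad\|\kappa\,\d_re\|\lesssim M^{1/2}
 \qquad\text{on }[0,T].
\end{equation}

The radial Sobolev inequality yields
$\kappa^2|e|^2\lesssim\E M^{1/2}\le R^{-2}$. Hence $u$ is bounded for
$r\ge r_*=R^{1-2/(d-1)}$. Since $|V|\gtrsim\vartheta$, \eqref{eq:g1} gives
$|g(u)-g(V)|\lesssim\ln(1/\vartheta)|e|$ in that region. For $r\le r_*$ we
have $V=1$, and we use \eqref{eq:g4}, \eqref{eq:e} and the
Gagliardo--Nirenberg inequality on $\R^d$. We obtain, for all small
$\delta>0$,
\begin{equation}\label{eq:rem}
\begin{aligned}
 \|\kappa(g(u)-\chi_Rg(v))\|_{L^2(r\ge r_*)}&\lesssim\ln(1/\vartheta)\E,\\
 \|\kappa(g(u)-\chi_Rg(v))\|_{L^2(r\le r_*)}&\lesssim_{T,\delta}R^{C\delta}\E.
\end{aligned}
\end{equation}

\subsection{The incoming wave}

Let $c_d=(d-1)(d-3)/4$. The function $Y=\kappa(u-1)$ solves
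$i\d_tY+\d_r^2Y=-H-H'$ on $r>0$, where
\[
 H=\kappa\chi_R\bigl(g(v)-c_dr^{-2}w\bigr),\qquad
 H'=\kappa\bigl(g(u)-\chi_Rg(v)-c_dr^{-2}e\bigr).
\]
We test this equation against a free wave that moves towards the origin.

Let $y_0$ be a zero of $1+b$, and set $a=b'(y_0)\neq0$ and $r_k=R+k+y_0$.
Away from $\xi=0$, the Fourier transform of $(y+i)\ln(1+y^2)$ is
$-2\pi i(\d_\xi+1)(e^{-|\xi|}/|\xi|)$, which does not vanish. So we can fix
$\Phi$ with
\[
 \hat\Phi\in C_c^\infty((-4,-3)),\qquad
 \int g(ay+i)\overline{\Phi(y)}\,dy=1.
\]
For $j=0,1,2$ define
\[
 \Psi_j(t)=N^{-3/2}M^{-1/2}(i\d_r^2)^{1-j}e^{it\d_r^2}
 \sum_{k=0}^{M-1}\Phi\bigl(N(\cdot-r_k)\bigr).
\]
Then $\d_t\Psi_{j+1}=\Psi_j$ and $\|\Psi_j\|\lesssim N^{-2j}$. Plancherel's
theorem in $t$ gives
\begin{equation}\label{eq:ls}
 \sup_r\|\d_r^l\Psi_0(\cdot,r)\|_{L^2_t}\lesssim N^{l-1/2}\qquad(l=0,1).
\end{equation}
These waves start in $[R,2R]$ and have velocities below $-6N=-6R/T$. By
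non-stationary phase, $\|\Psi_j(T)\|_{L^2(r>0)}=O(R^{-\infty})$.

Let $\chi_1$ be smooth, equal to $0$ for $r\le1/2$ and to $1$ for $r\ge1$.
We pair the equation for $Y$ with $\chi_1\Psi_0$ in $L^2$ and integrate over
$[0,T]$. The boundary term at $t=T$ is $O(R^{-\infty})$. So is the one at
$t=0$, because $\chi_1Y(0)$ is $O(M^{1/2})$ in every $H^k$ and $\Psi_0$ has
frequencies of size $N$. With \eqref{eq:ls}, we get
\begin{equation}\label{eq:dual}
 \Bigl|\int_0^T(H+H',\chi_1\Psi_0)\,dt\Bigr|
 \lesssim N^{1/2}\|Y\|_{L^2((0,T)\times(1/2,1))}+o(\E).
\end{equation}
By \eqref{eq:e}, \eqref{eq:rem} and \eqref{eq:ls}, the contribution of $H'$ to
the left side is at most
\[
 CT\ln(1/T)\E+C_{T,\delta}R^{C\delta}(r_*/N)^{1/2}\E.
\]
The last term is $o(\E)$ if $\delta$ is small.

On the support of $H$ we have $\chi_1=1$. Integrating by parts twice in
time,
\[
 \int_0^T(H,\Psi_0)\,dt=-(H(0),\Psi_1(0))+(\d_tH(0),\Psi_2(0))
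 +\int_0^T(\d_t^2H,\Psi_2)\,dt+o(\E).
\]
The second term on the right is $O(N^{-4}M^{1/2}\ln N)=o(\E)$. The third is
$O(T\ln(1/T)\E)$ by \eqref{eq:m2}. In the first, write
\[
 g(\phi)=N^{-1}g(N\phi)-\lambda\ln(N^2)\phi.
\]
The parts of $H(0)$ that come from $\ln(N^2)\phi$ and from $r^{-2}w(0)$ are
$O(R)$ in every $H^k$, so they contribute $O(R^{-\infty})$. Next,
$N\phi(r_k+y/N)$ is $O(1+|y|)$, and for each $y$ it tends to $ay+i$ uniformly
in $k$. By dominated convergence,
\[
 (H(0),\Psi_1(0))=N^{-7/2}M^{-1/2}\sum_{k=0}^{M-1}\bigl(\kappa(r_k)+o(1)\bigr).
\]
Since $\kappa(r_k)\ge1$, this has modulus at least $(1-o(1))\E$.

Now fix $T$ so small that the terms $O(T\ln(1/T)\E)$ add up to at most
$\E/2$. For large $R$, \eqref{eq:dual} then gives
\[
 \E\lesssim N^{1/2}R^{-(d-1)/2}\|u-1\|_{L^2((0,T)\times B(0,1))}.
\]
Since $\E N^{-1/2}=M^{1/2}N^{-4}\sim T^{9/2}R^{-7/2}$, Theorem~\ref{thm:2}
follows.

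\end{document}
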